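# Von Neumann's inequality in three variables and Nehari's theorem in two variables fail for every constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that there is no constant $C$ such that $\|p(T_1,T_2,T_3)\|\le C\sup_{\mathbb D^3}|p|$ for all polynomials $p$ and all triples of commuting contractions. We also construct a compact small Hankel operator on $H^2(\mathbb D^2)$ with no symbol in $L^p$ for any $p>2$. Hence weak factorization fails on the bidisc, iterated commutators do not characterize product BMO, and commutant lifting fails for the simplest bi-isometry even if the norm is allowed to increase.

## 1. Introduction

Bercovici, Douglas and Foias [BDF] study pairs of commuting isometries by means of the commutant lifting theorem for a single operator. That theorem has two classical consequences: Andô's inequality for two commuting contractions, and Nehari's theorem on Hankel operators. The corresponding statements for a pair are von Neumann's inequality for three commuting contractions and Nehari's theorem on the bidisc. Whether they hold up to a constant has been a basic open question in multivariable operator theory. We show that neither does.

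Throughout, $\mathbb N=\{0,1,2,\dots\}$, and tori carry Haar probability measure. The *spectrum* of a function on a torus is the support of its Fourier transform.

### Von Neumann's inequality

Let $K_d(n)$ be the least constant such that
$$\|p(T_1,\dots,T_d)\|\le K_d(n)\,\|p\|_\infty,\qquad \|p\|_\infty=\sup_{\mathbb D^d}|p|,$$
for all commuting Hilbert space contractions and all polynomials of degree at most $n$.

By the theorems of von Neumann and Andô [A], $K_1=K_2=1$. Kaijser and Varopoulos [V] and Crabb and Davie [CD] showed that the constant $1$ fails for $d=3$. Varopoulos and Dixon [D] obtained lower bounds that grow with $d$. Whether $\sup_nK_d(n)$ is finite has remained open for every fixed $d\ge3$; see [Pa, Ch. 5], [Pi, Ch. 1] and, for the recent state of the problem, [HW]. The best upper bounds are due to Hartz [H]. He proved that $K_d(n)\le C_d(\log (n+1))^{d-2}$, and that a uniform constant does exist for *homogeneous* polynomials in three variables.

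**Theorem A.** *For every integer $\ell\ge1$ there are commuting nilpotent contractions $T_1,T_2,T_3$ on a finite-dimensional Hilbert space, and a polynomial $p$ of degree less than $3^{\ell^3+1}$, such that*
$$\|p\|_\infty\le1,\qquad \|p(T_1,T_2,T_3)\|\ge 2^{-14}\sqrt\ell .$$

**Corollary 1.**

1. *For $d\ge3$ and $n\ge2$, $K_d(n)\ge c_d(\log n)^{\lfloor d/3\rfloor/6}$ with $c_d>0$.*
2. *There is a single triple $T$ of commuting contractions with $\sup\{\|p(T)\|:\|p\|_\infty\le1\}=\infty$.*
3. *Some function in the polydisc algebra $A(\mathbb D^3)$ has infinite Schur–Agler norm; that is, it is unbounded on commuting triples of strict contractions.*
4. *There is no uniform constant for homogeneous polynomials in four variables.*

### Nehari's theorem

For $b\in H^2(\mathbb D^2)$ define the small Hankel form on analytic polynomials by
$$H_b(f,g)=\int_{\mathbb T^2}fg\,\overline b ,$$
and let $\|H_b\|$ be its norm on $H^2\times H^2$. A *symbol* of $H_b$ is a function on $\mathbb T^2$ whose analytic projection is $b$. The Nehari problem asks whether every bounded $H_b$ has a bounded symbol. Equivalently, it asks whether $H^1(\mathbb D^2)$ equals the weak product $H^2\odot H^2$. This is the Banach space of sums $\sum f_jg_j$, normed by $\inf\sum\|f_j\|_2\|g_j\|_2$.

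A positive answer was published by Ferguson and Lacey [FL], in the form of a characterization of product BMO by iterated commutators. The proof was later found to have a gap, and the problem has since been regarded as open [HTV, BP]. Holmes, Treil and Volberg [HTV] proved a dyadic analogue. Bampouras and Perfekt [BP] proved that a bounded symbol exists when the operator belongs to a Schatten class $S^p$, $p<\infty$. In the negative direction, Ortega-Cerdà and Seip [OS] showed that the best constant on $\mathbb D^d$ grows at least exponentially with $d$.

**Theorem B.** *For every $n\ge1$ there is an analytic polynomial $b_n$ in two variables with*
$$\|H_{b_n}\|\le30,\qquad \tfrac12\le\|b_n\|_2\le1,\qquad \|b_n\|_1\le 2/\sqrt n .$$

**Corollary 2.**

1. *There is $b\in H^2(\mathbb D^2)$ such that $H_b$ is compact but has no symbol in $L^p(\mathbb T^2)$ for any $p>2$.*
2. *For no $q\in[1,2)$ is $H^q(\mathbb D^2)$ contained in $H^2\odot H^2$.*
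3. *There is a function outside product BMO whose iterated commutator with the two partial Hilbert transforms is bounded on $L^2(\mathbb T^2)$.*
4. *Some compact operator $H^2\to\overline{H^2}$ intertwines the bi-isometry $(M_{z_1},M_{z_2})$ with the compressions of the bilateral shifts to $\overline{H^2}$, but has no bounded intertwining lifting $H^2\to L^2(\mathbb T^2)$.*

Chang [Ch] characterized the measures on $\mathbb D^2$ for which Poisson extension is bounded from $L^2(\mathbb T^2)$ to $L^2(\mu)$. It was not known whether her condition is necessary when only holomorphic functions are tested [CDH]. Our construction settles this too.

**Theorem C.** *There is a finite measure $\mu$ on $\mathbb D^2$ such that $H^2(\mathbb D^2)$ embeds boundedly in $L^2(\mu)$, while Poisson extension is unbounded from $L^2(\mathbb T^2)$ to $L^2(\mu)$.*

The two constructions are independent. Both use a finite set with several conflicting linear orders, one for each variable. We use the following classical ideas:

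- Foguel–Hankel block matrices [Pa, Ch. 10];
- outer functions on ordered groups [HL];
- a Schur-type recursion for prescribing lacunary coefficients, in the spirit of [F];
- the lexicographic extremal examples for the Erdős–Szekeres theorem;
- the critical branching process behind Carleson's counterexample [C].

## 2. Three commuting contractions

We construct a set $S\subset\mathbb N^3$ of $\ell^3$ frequencies with two properties. There is a triple $T$ with $|\sum_{m\in S}\hat p(m)|\le3\ell\|p(T)\|$ for every $p$. There is also a polynomial bounded by $1$ whose coefficients on $S$ are all at least a constant times $\ell^{-3/2}$.

### 2.1. The frequencies

Let $I=\{1,\dots,\ell\}^3$. Define linear orders $\prec_1,\prec_2,\prec_3$ on $I$ by comparing $(a,b,c)$ lexicographically through
$$(-a,b,c),\qquad (a,-b,c),\qquad (a,b,-c),$$
respectively.

Let $\{i,j,k\}=\{1,2,3\}$. The orders $\prec_j$ and $\prec_k$ agree on two distinct elements exactly when the first position in which those elements differ is $i$. The elements of a sequence increasing in both orders therefore have distinct $i$-th entries. Thus:

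$$\text{a sequence increasing in two of the three orders has at most $\ell$ terms.}\tag{1}$$

Let $\rho_i:I\to\{0,\dots,\ell^3-1\}$ be the increasing bijection for $\prec_i$. Put
$$m^\kappa=\big(3^{\rho_1(\kappa)},3^{\rho_2(\kappa)},3^{\rho_3(\kappa)}\big),\qquad S=\{m^\kappa:\kappa\in I\}.$$
Every element of $S$ has odd coordinates and is determined by any one of them.

### 2.2. The operators

**Proposition 3.** *There are commuting nilpotent contractions $T_1,T_2,T_3$ on a finite-dimensional Hilbert space such that, for every polynomial $p$,*
$$\Big|\sum_{m\in S}\hat p(m)\Big|\le3\ell\,\|p(T)\|.$$

*Proof.* **Majority cuts.** For $m\in S$ and $r\in\mathbb N^3$ with $r\le m$ coordinatewise, put
$$\chi_m(r)=\begin{cases}1&\text{if $r_i>m_i/2$ for at least two indices $i$,}\\0&\text{otherwise.}\end{cases}$$
This function is nondecreasing, with $\chi_m(0)=0$ and $\chi_m(m)=1$. Since the coordinates of $m$ are odd,
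$$\chi_m(m-r)=1-\chi_m(r).\tag{2}$$

Write $(r,i)$ for the lattice edge from $r$ to $r+e_i$. Call it an *$m$-cut* if $r+e_i\le m$, $\chi_m(r)=0$ and $\chi_m(r+e_i)=1$. In that case $m_i=2r_i+1$, so an edge is an $m$-cut for at most one $m\in S$. By (2), the reflected edge $(m-r-e_i,i)$ is also an $m$-cut.

We claim that *every increasing lattice path contains at most $3\ell$ cuts.* It contains at most one $m$-cut for each $m$, because $\chi_m$ is nondecreasing. The endpoint $x$ of an $m$-cut satisfies $m_j/2<x_j\le m_j$ for two indices $j$. Call this pair of indices the type of the cut.

Suppose an $m$-cut precedes an $m'$-cut of the same type on the path. For both indices $j$ of that type we get $m_j/2<m_j'$. Since $m_j$ and $m_j'$ are distinct powers of $3$, this gives $m_j<m_j'$. By (1), each of the three types occurs at most $\ell$ times. This proves the claim.

**Weighted shifts.** Let $h(r)$ be the largest number of cuts on an increasing path starting at $r\in\mathbb N^3$. Then $h$ has finite support and $h(0)\le3\ell$. The differences
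$$d_i(r)=h(r)-h(r+e_i)$$
are nonnegative, and $d_i(r)\ge1$ when $(r,i)$ is a cut.

Let $\mathcal H$ have orthonormal basis $\{\delta_r:h(r)>0\}$, and set $\delta_r=0$ when $h(r)=0$. Put $u_r=\sqrt{h(r)}\,\delta_r$. The formula
$$B_iu_r=u_{r+e_i}\qquad(r\in\mathbb N^3)$$
defines commuting nilpotent contractions on $\mathcal H$. Their defect operators $D_i=(1-B_i^*B_i)^{1/2}$ satisfy $D_iu_r=\sqrt{d_i(r)}\,\delta_r$.

If $(r,i)$ is an $m$-cut, put
$$\Gamma_i\delta_r=\frac{\delta_s}{\sqrt{d_i(r)d_i(s)}},\qquad s=m-r-e_i .$$
Otherwise put $\Gamma_i\delta_r=0$. Reflection is an involution on the cuts in direction $i$, and the denominators are at least $1$. Hence $\|\Gamma_i\|\le1$.

Let $X_i=D_i\Gamma_iD_i$. For all $r,s\in\mathbb N^3$, with $m=r+s+e_i$, we have
$$\langle X_iu_r,u_s\rangle=\begin{cases}\chi_m(r+e_i)-\chi_m(r)&\text{if }m\in S,\\0&\text{otherwise.}\end{cases}\tag{3}$$

**The triple.** On $\mathcal H\oplus\mathcal H$ define the nilpotent operators
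$$T_i=\begin{pmatrix}B_i&0\\X_i&B_i^*\end{pmatrix}.$$
The row operator $(D_i\ \ B_i^*)$ is a contraction, since $D_i^2+B_i^*B_i=1$. Therefore
$$\|T_i(x,y)\|^2\le\|B_ix\|^2+\|\Gamma_iD_ix\|^2+\|y\|^2\le\|x\|^2+\|y\|^2 ,$$
and each $T_i$ is a contraction.

The lower left entry of a product $T_{i_q}\cdots T_{i_1}$ is
$$Y=\sum_{k=1}^qB_{i_q}^*\cdots B_{i_{k+1}}^*X_{i_k}B_{i_{k-1}}\cdots B_{i_1}.$$
Put $\alpha=e_{i_1}+\dots+e_{i_q}$ and $m=r+s+\alpha$. By (3), the sum for $\langle Yu_r,u_s\rangle$ telescopes:
$$\langle Yu_r,u_s\rangle=\begin{cases}\chi_m(r+\alpha)-\chi_m(r)&\text{if }m\in S,\\0&\text{otherwise.}\end{cases}$$
This depends on the product only through $\alpha$. The same is true of the diagonal entries, so the $T_i$ commute.

Taking $r=s=0$ gives
$$\big\langle p(T)(u_0,0),(0,u_0)\big\rangle=\sum_{m\in S}\hat p(m).$$
Since $\|u_0\|^2=h(0)\le3\ell$, the proposition follows. ∎

### 2.3. The polynomial

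We first construct a bounded function that is analytic both for an order of its variables and for the reverse order.

**Lemma 4.** *There is a trigonometric polynomial $F$ on $\mathbb T^\ell$ with the following properties.*

- (a) *$\|F\|_\infty\le1$.*
- (b) *Every frequency of $F$ is a nonzero vector in $\{-1,0,1\}^\ell$ whose first and last nonzero entries equal $+1$.*
- (c) *$\hat F(e_k)\ge1/(16\sqrt\ell)$ for $1\le k\le\ell$.*

*Proof.* Let $\varepsilon=1/(6\sqrt\ell)$ and $F_0=0$. We construct smooth functions $F_k(t_1,\dots,t_k)$ with $|F_k|<1$ everywhere.

Given $F_{k-1}$, let $w=1-|F_{k-1}|^2$ and expand the smooth real function $\log w$ as $\sum_\nu c_\nu t^\nu$. Let $\Pi\subset\mathbb Z^{k-1}$ be the set of nonzero vectors whose first nonzero entry is positive. Put
$$\sigma_k=\exp\Big(c_0+2\sum_{\nu\in\Pi}c_\nu t^\nu\Big),\qquad F_k=F_{k-1}+\varepsilon t_k\sigma_k .$$
The function $\sigma_k$ is smooth and $|\sigma_k|=w$. Since $\Pi$ is closed under addition, $\sigma_k$ has spectrum in $\Pi\cup\{0\}$ and mean $e^{c_0}$.

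We have
$$1-|F_k|^2=w(1-y),\qquad y=2\varepsilon\operatorname{Re}\big(\overline{F_{k-1}}\,t_k\sigma_k/w\big)+\varepsilon^2w .$$
Here $|y|\le3\varepsilon\le\frac12$, so $|F_k|<1$. Integrating first in $t_k$ gives $\int y\le\varepsilon^2$. Since $\log(1-y)\ge-y-y^2$ for $|y|\le\frac12$,
$$\int\log(1-|F_k|^2)\ge\int\log(1-|F_{k-1}|^2)-10\varepsilon^2 .$$
At every step $k\le\ell$ we therefore have $c_0\ge-10/36$, and so $e^{c_0}\ge3/4$.

Every frequency of $F_\ell=\varepsilon\sum_kt_k\sigma_k$ is nonzero, and its first and last nonzero entries are positive. Moreover
$$\hat F_\ell(e_k)=\varepsilon\int\sigma_k\ge\frac1{8\sqrt\ell}.$$
Let $F$ be the convolution of $F_\ell$ with the probability density $\prod_k(1+\operatorname{Re}t_k)$. This removes all frequencies outside $\{-1,0,1\}^\ell$, halves the coefficients at the $e_k$, and does not increase the supremum norm. ∎

**Proposition 5.** *There is an analytic polynomial $p$ in three variables, of degree less than $3^{\ell^3+1}$, with $\|p\|_\infty\le1$ and $\hat p(m)\ge(16\sqrt\ell)^{-3}$ for all $m\in S$.*

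*Proof.* Extend $F$ to $\overline{\mathbb D}^\ell$ by reading $t_k^{-1}$ as $\overline{t_k}$. The extension is real-affine in each variable separately, so it is still bounded by $1$. On the torus $\mathbb T^I$, with coordinates $t_{abc}$, define
$$G_{ab}=F(t_{ab1},\dots,t_{ab\ell}),\qquad G_a=F(G_{a1},\dots,G_{a\ell}),\qquad G=F(G_1,\dots,G_\ell).$$
Then $\|G\|_\infty\le1$.

Call a trigonometric polynomial on $\mathbb T^I$ *admissible* if each of its frequencies $\nu$ is a nonzero element of $\{-1,0,1\}^I$ and, for each $i$, takes the value $+1$ at the $\prec_i$-largest element of its support. Each coordinate function is admissible.

Each composition above has the form $F(g_1,\dots,g_\ell)$, where the $g_k$ depend on disjoint blocks of variables. In each of the three orders these blocks are intervals, arranged either as $1,\dots,\ell$ or as $\ell,\dots,1$.

Suppose the $g_k$ are admissible, and consider the monomial of $F$ with frequency $\eta$. It becomes
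$$\prod_{\eta_k=1}g_k\prod_{\eta_k=-1}\overline{g_k}.$$
Every frequency of this product has entries in $\{-1,0,1\}$, and is nonzero on block $k$ exactly when $\eta_k\ne0$. In each order, the largest block on which it is nonzero corresponds to the first or the last nonzero entry of $\eta$. By (b), that block carries $g_k$ rather than $\overline{g_k}$. So $F(g_1,\dots,g_\ell)$ is admissible.

Furthermore, a frequency supported in block $k$ alone can arise only from $\eta=e_k$. Hence $G$ is admissible, and its coefficient at the monomial $t_{abc}$ is
$$\hat F(e_a)\hat F(e_b)\hat F(e_c)\ge(16\sqrt\ell)^{-3}.$$

Obtain $p$ from $G$ by substituting $t_\kappa=z^{m^\kappa}$ for $z\in\mathbb T^3$. A frequency $\nu$ becomes the vector with coordinates $\sum_\kappa\nu_\kappa3^{\rho_i(\kappa)}$. These are balanced ternary expansions with leading digit $+1$, so they lie strictly between $0$ and $3^{\ell^3}/2$. Thus $p$ is an analytic polynomial of the stated degree, and $\|p\|_\infty\le1$. Balanced ternary expansions are unique, so $\hat p(m^\kappa)$ is the coefficient of $t_\kappa$ in $G$. ∎

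**Proof of Theorem A.** Propositions 3 and 5 give
$$\|p(T)\|\ge\frac{\ell^3(16\sqrt\ell)^{-3}}{3\ell}=\frac{\sqrt\ell}{12288}.\qquad∎$$

**Proof of Corollary 1.** For (1), take the product of $\lfloor d/3\rfloor$ copies of $p$ in disjoint triples of variables. Let the triples act on separate tensor factors, and choose $\ell$ of order $(\log n)^{1/3}$. Small $n$ are covered by $K_d(n)\ge1$.

For (2), take the direct sum of the triples $T^{(\ell)}$ from Theorem A.

For (3), nilpotence shows that each map $f\mapsto f(T^{(\ell)})$ is bounded on $A(\mathbb D^3)$. The norms of these maps are unbounded. The uniform boundedness principle gives $f$ with $\sup_\ell\|f(T^{(\ell)})\|=\infty$, and $f(rT^{(\ell)})\to f(T^{(\ell)})$ as $r\uparrow1$.

For (4), homogenize $p$ with a fourth variable, which preserves its supremum on the torus, and take $T_4=1$. ∎

## 3. Hankel forms on the bidisc

### 3.1. The symbol

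Fix $n$ and let $U=\{0,1\}^n$. Let $V$ be the tree consisting of all binary words of length at most $n$, together with one extra child $u*$ for each $u\in U$. For $u\in U$, write
$$u_0=\emptyset,\quad u_1,\ \dots,\ u_n=u,\quad u_{n+1}=u*$$
for the successive prefixes of $u*$.

Let $<_1$ be the dictionary order on $V$ with $0$ before $1$, and $<_2$ the dictionary order with $1$ before $0$. In both orders a word precedes its extensions, and a word together with its extensions forms an interval. Siblings are ordered oppositely by $<_1$ and $<_2$.

Let $\phi$ be a Fejér mean of the indicator of a half circle $E$, of degree at most $D$, where $D\ge1$. Then
$$0\le\phi\le1,\qquad\int\phi^2\le\tfrac12 .$$
Let $Q\ge4D+2$ be an integer. Put $N_i(\emptyset)=0$, and $N_i(v)=Q^k$ if $v$ is the $k$-th nonempty word in the order $<_i$.

For $1\le|v|\le n$ and $u\in U$, define on $\mathbb T^2$
$$\tau_v=z_1^{2N_1(v)}z_2^{-2N_2(v)},\qquad \omega_u=z_1^{3N_1(u*)}z_2^{3N_2(u*)},$$
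$$\beta_u=\prod_{k=1}^n\phi(\tau_{u_k}),\qquad b=\sum_{u\in U}\omega_u\beta_u .$$
The opposite signs of the exponents in $\tau_v$ are essential.

Expanding $\beta_u$ or $\beta_u^2$ gives multiples of terms $z^\xi=\prod_k\tau_{u_k}^{c_k}$ with $|c_k|\le2D$. The *depth* $q$ of such a term is the largest $k$ with $c_k\ne0$, or $0$ if there is none. For $1\le j\le n+1$,
$$4D\sum_{k<j}N_i(u_k)\le\frac{4D}{Q-1}N_i(u_j)<N_i(u_j).$$
Hence a term of depth $q$ satisfies, for $i=1,2$,
$$|\xi_i|<N_i(u_{q+1}),\tag{4}$$
$$|\xi_i|>N_i(u_q)\quad\text{and}\quad\xi_1\xi_2<0\qquad\text{if }q\ge1.\tag{5}$$

By (4), the spectrum of $\omega_u\beta_u$ lies in
$$\big(2N_1(u*),4N_1(u*)\big)\times\big(2N_2(u*),4N_2(u*)\big).\tag{6}$$
So $b$ is an analytic polynomial. These rectangles are disjoint, and (5) gives $\int\beta_u^2=(\int\phi^2)^n$. Therefore $\|b\|_2\le1$.

### 3.2. An embedding inequality for analytic functions

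Put $R(v)=[0,N_1(v))\times[0,N_2(v))$, and let $A_u$ be the Fourier projection onto $R(u*)$.

**Lemma 6.** *For every $f\in H^2(\mathbb D^2)$,*
$$\sum_{u\in U}\|\beta_uA_uf\|_2^2\le98\,\|f\|_2^2 .$$

*Proof.* For $0\le j,k\le n$, let $f_{u,j,k}$ be the part of $f$ with frequencies in
$$[N_1(u_j),N_1(u_{j+1}))\times[N_2(u_k),N_2(u_{k+1})).\tag{7}$$
Let $f_{u,K}$ be the sum of the $f_{u,j,k}$ with $\max(j,k)=K$. Its spectrum lies in $R(u_{K+1})\setminus R(u_K)$, and $A_uf=\sum_{K=0}^nf_{u,K}$.

**Step 1: nonadjacent layers are orthogonal.** Let $K+2\le K'\le n$. Suppose that $r\in R(u_{K+1})$, that $z^\xi$ is a term of $\beta_u^2$ of depth $q$, and that $r+\xi\in\mathbb N^2$.

If $q\ge K+1$, then (5) makes one coordinate of $r+\xi$ negative, which is impossible. So $q\le K$, and (4) gives
$$r_i+\xi_i<2N_i(u_{K+1})\le N_i(u_{K'}),\qquad i=1,2.$$
Thus $r+\xi$ is not a frequency of $f_{u,K'}$. It follows that $\beta_uf_{u,K}\perp\beta_uf_{u,K'}$. Separating even and odd $K$, we get
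$$\|\beta_uA_uf\|_2^2\le2\sum_K\|\beta_uf_{u,K}\|_2^2 .\tag{8}$$

**Step 2: a single rectangle.** Let $l=\min(j,k)$. The difference $\xi$ of two points of (7) satisfies $|\xi_i|<N_i(u_{l+1})$ for at least one $i$. By (5), terms of $\beta_u^2$ of depth greater than $l$ contribute nothing to $\int\beta_u^2|f_{u,j,k}|^2$. The remaining terms sum to
$$\Big(\int\phi^2\Big)^{n-l}\prod_{q=1}^l\phi(\tau_{u_q})^2\le2^{l-n}.$$
Hence $\|\beta_uf_{u,j,k}\|_2^2\le2^{l-n}\|f_{u,j,k}\|_2^2$.

Within each layer, apply Cauchy–Schwarz with the weights $2^{-|j-k|/2}$. Their sum is at most $2\sum_{s\ge0}2^{-s/2}<7$. Together with (8), this gives
$$\sum_u\|\beta_uA_uf\|_2^2\le14\sum_{u,j,k}2^{\max(j,k)-n}\,2^{-|j-k|/2}\,\|f_{u,j,k}\|_2^2 .\tag{9}$$

**Step 3: counting.** Fix $r\in\mathbb N^2$. Let $a_i$ be the $<_i$-largest word with $N_i(a_i)\le r_i$. If $r$ lies in the rectangle (7), then
$$u_j\le_1a_1<_1u_{j+1},\qquad u_k\le_2a_2<_2u_{k+1}.$$
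So $u_j$ is a prefix of $a_1$ and $u_{j+1}$ is not. Likewise $u_k$ is a prefix of $a_2$ and $u_{k+1}$ is not.

We claim that $\min(j,k)$ is the length $l$ of the longest common prefix of $a_1$ and $a_2$. This is immediate if $j\ne k$. If $j=k$, a common prefix of length $j+1$ would be a sibling of $u_{j+1}$ preceding it in both orders, which is impossible. In particular, $l$ depends only on $r$.

For each $u$, at most one pair $(j,k)$ occurs. If $\max(j,k)=K$, then $u_K$ is a prefix of $a_1$ or of $a_2$, which allows at most $2\cdot2^{n-K}$ choices of $u$. The total weight of $|\hat f(r)|^2$ in the sum on the right of (9) is therefore at most
$$2\sum_{K\ge l}2^{-(K-l)/2}<7.$$
Since $14\cdot7=98$, the lemma follows. ∎

### 3.3. Proof of Theorem B

**The Hankel norm.** Let $A_u'$ be the Fourier projection onto
$$\big([0,4N_1(u*))\times[0,4N_2(u*))\big)\setminus R(u*).$$
For each $i$, the intervals $[N_i(u*),4N_i(u*))$, $u\in U$, are disjoint. Hence
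$$\sum_u\|A_u'f\|_2^2\le2\|f\|_2^2 .$$

Let $f,g$ be analytic polynomials. By (6), in $\int fg\,\overline{\omega_u}\beta_u$ we may replace $f$ by $A_uf+A_u'f$, and similarly for $g$. Also by (6), the product $(A_uf)(A_ug)$ contributes zero. Since $0\le\beta_u\le1$,
$$|H_b(f,g)|\le\sum_u\Big(\|A_u'f\|_2\|A_u'g\|_2+\|\beta_uA_uf\|_2\|A_u'g\|_2+\|A_u'f\|_2\|\beta_uA_ug\|_2\Big).$$
Cauchy–Schwarz and Lemma 6 give
$$\|H_b\|\le2+2\sqrt{2\cdot98}=30$$
for all choices of $n$, $\phi$ and $Q$ above.

**The $L^1$ and $L^2$ norms.** Let $t_v$ $(1\le|v|\le n)$ and $w_u$ $(u\in U)$ be independent and uniform on $\mathbb T$. Put
$$\tilde b_\phi=\sum_uw_u\prod_{k=1}^n\phi(t_{u_k}).$$

In any fixed nontrivial product of integer powers of the $\tau_v$ and $\omega_u$, the exponent of $z_1$ is a nonzero polynomial in $Q$. So the product has integral zero for large $Q$. By Weyl's criterion, the joint distribution of $(\tau_v,\omega_u)$ converges to that of $(t_v,w_u)$ as $Q\to\infty$. Hence $\|b\|_p\to\|\tilde b_\phi\|_p$ for $p=1,2$. As the Fejér means $\phi$ tend to $1_E$, dominated convergence gives $\|\tilde b_\phi\|_p\to\|\tilde b_{1_E}\|_p$.

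By orthogonality, $\|\tilde b_{1_E}\|_2^2=2^n2^{-n}=1$. The function $\tilde b_{1_E}$ vanishes unless some $u$ has $t_{u_k}\in E$ for all $1\le k\le n$. Let $s_n$ be the probability of this event. Considering the two children of the root gives
$$s_0=1,\qquad s_{n+1}=1-(1-s_n/2)^2=s_n(1-s_n/4).$$
Thus $1/s_{n+1}\ge1/s_n+1/4$, and $s_n\le4/(n+4)$. By Cauchy–Schwarz,
$$\|\tilde b_{1_E}\|_1\le\sqrt{s_n}<2/\sqrt n .$$
Choose first $\phi$ close enough to $1_E$ and then $Q$ large enough. The resulting $b$ is the required $b_n$. ∎

### 3.4. Proof of Corollary 2

By Hölder's inequality and Theorem B, $\|b_n\|_p\to\infty$ for every $p>2$, and $\|b_n\|_q\to0$ for $1\le q<2$.

(1) Let $\mathcal X$ be the closure of the analytic polynomials in the norm $\|H_b\|$. It is a Banach space of compact forms, and $\|b\|_2\le\|H_b\|$. For $p>2$, the set $\{b\in\mathcal X:\|b\|_p\le M\}$ is convex and symmetric, and it is closed by Fatou's lemma. If it had an interior point it would contain a ball about $0$, contradicting $\|b_n\|_p\to\infty$.

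Baire's theorem, applied with $p=2+1/k$ and integer $M$, gives $b\in\mathcal X$ lying in no $L^p$ with $p>2$. By M. Riesz's theorem in each variable, the analytic projection is bounded on $L^p(\mathbb T^2)$ for $1<p<\infty$. So $H_b$ has no symbol in $L^p$ for any $p>2$.

(2) If $H^q\subset H^2\odot H^2$, the inclusion is bounded by the closed graph theorem. Then
$$\tfrac14\le\|b_n\|_2^2\le\|H_{b_n}\|\,\|b_n\|_{H^2\odot H^2}\le C\|b_n\|_q\to0,$$
a contradiction.

(3) Take $b$ from (1). Let $P_i$ be the Riesz projection in the $i$-th variable, so that the partial Hilbert transform is, up to a scalar, $2P_i-1$. Since $b$ is analytic,
$$[P_1,[P_2,M_b]]=P_1P_2M_b(1-P_1)(1-P_2).$$
The matrix of this operator is $\big(\hat b(r+s+(1,1))\big)_{r,s\in\mathbb N^2}$, so its norm is at most $\|H_b\|$.

On the other hand, every function in product BMO has the form $\psi_0+P_1\psi_1+P_2\psi_2+P_1P_2\psi_3$ with bounded $\psi_j$ [CF]. Such a function lies in $L^4$, and $b$ does not.

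(4) With the same $b$, let $Xf=P_{\overline{H^2}}(\overline bf)$. This is the compact operator representing $H_b$, and it has the stated intertwining property. Suppose $Y:H^2\to L^2$ is bounded, commutes with multiplication by $z_1$ and $z_2$, and satisfies $P_{\overline{H^2}}Y=X$.

With $\psi=Y1$ we get $\|\psi f\|_2\le\|Y\|\|f\|_2$ for analytic polynomials $f$, and hence for all trigonometric polynomials. So $\psi$ is bounded. Then $\overline\psi$ is a bounded symbol of $H_b$, contradicting (1). ∎

**Remark.** The Cayley transform gives isometries from $H^p(\mathbb D^2)$ onto $H^p(\mathbb C_+^2)$, for $p=1,2$, that are compatible with products. So weak factorization also fails on the product of two half-planes. There it is equivalent to the lower bound for Hankel operators in terms of product BMO [BP, §1]. The characterization stated in [FL] is therefore false in its original setting as well.

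### 3.5. Proof of Theorem C

Let $\mu_n$ be the sum over $u\in U$ of the images of the measures $\beta_u^2\,dm$ under
$$z\mapsto\big(e^{-1/N_1(u*)}z_1,\ e^{-1/N_2(u*)}z_2\big),$$
where $m$ is Haar measure on $\mathbb T^2$. Its mass is at most $1$. The Poisson extension of $f\in L^2(\mathbb T^2)$ has squared norm $\sum_u\|\beta_u\mathcal P_uf\|_2^2$ in $L^2(\mu_n)$, where $\mathcal P_u$ is the Fourier multiplier with symbol
$$\exp\big(-|r_1|/N_1(u*)-|r_2|/N_2(u*)\big).$$

On $\mathbb N^2$, the symbol of $\mathcal P_u-A_u$ has modulus at most
$$\sum_{i=1}^2\min\big(r_i/N_i(u*),\ N_i(u*)/r_i\big).$$
For each $i$, the numbers $N_i(u*)$ are distinct powers of $Q$. So the sum over $u$ of the squares of these bounds is at most an absolute constant. With Lemma 6, this gives
$$\int|f|^2d\mu_n\le C\|f\|_2^2\qquad(f\in H^2(\mathbb D^2)),$$
where $C$ is absolute.

Now test Poisson extension on $Z=\sum_u\beta_u^2$. Let $Q\to\infty$ and consider a fixed monomial in the $\tau_v$. If it involves only prefixes of $u$, the multiplier $\mathcal P_u$ on it tends to $1$. Otherwise it involves a word that follows $u*$ in one of the two orders, and the multiplier tends to $0$. In the independent model of §3.3, $\mathcal P_u$ thus becomes the conditional expectation $\mathbb E_u$ given $t_{u_1},\dots,t_{u_n}$.

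Next let $\phi\to1_E$. On the event $\beta_u=1$ we then have $\mathbb E_uZ=1+n/2$: the leaf $u$ contributes $1$, and each of the $n$ side branches contributes $\frac12$. In this limit,
$$\|Z\|_2^2=\sum_u\int\beta_u^2\,\mathbb E_uZ=1+\frac n2,\qquad\sum_u\|\beta_u\mathbb E_uZ\|_2^2=\Big(1+\frac n2\Big)^2 .$$
So, for suitable $\phi$ and $Q$, the squared norm of Poisson extension into $L^2(\mu_n)$ is at least $n/2$. The measure $\mu=\sum_{k\ge1}2^{-k}\mu_{4^k}$ has the required properties. ∎

## 4. A remaining question

Theorem A and Hartz's upper bound give
$$c(\log n)^{1/6}\le K_3(n)\le C\log n\qquad(n\ge2).$$
We have not determined the exact order of growth.
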